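# The transcendental part of a projective Poisson manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The symplectic leaves of a complex projective Poisson manifold are usually not algebraic. We determine the source of their transcendence for all simply connected projective manifolds, and in particular for all Fano manifolds, in any dimension and any rank. The maximal algebraic subvarieties of the leaves are the fibers of a rational map. This map is Poisson, and the bracket on its base is a constant bivector of a commutative linear algebraic group. The proof rests on the boundary case of the Bogomolov–McQuillan theorem: a foliation without quotients of negative slope is numerically flat modulo its algebraic part.

## 1 Introduction

This paper addresses the problem of describing the symplectic foliation of a projective Poisson manifold up to birational equivalence. Classifications exist in dimension three [CL, Dr1, LPT1, Po]; see the survey [Py]. In higher dimensions the known structure theorems impose conditions on the leaves or on the singularities. Druel, Pereira, Pym and Touzet treat manifolds with a compact leaf of finite fundamental group [DPPT1], and codimension one foliations of weak Fano manifolds which are regular in codimension two [DPPT2]. We impose no condition on the Poisson structure.

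Let $(X,\pi)$ be a simply connected projective Poisson manifold, with symplectic foliation $\mathcal F$ of rank $2q$. There is a rational map $f:X\dashrightarrow B$ whose very general fiber is the largest algebraic subvariety tangent to $\mathcal F$ through a very general point. The foliation $\mathcal F$ is pulled back from $B$, so all of its transcendence is carried by $B$. We prove the following.

1. The field $\mathbb C(B)$ is closed under the Poisson bracket of $\mathbb C(X)$ (Proposition 6.2).
2. The induced bracket $\pi_B$ is defined by an element of $\wedge^2\mathrm{Lie}(A)$, where $A$ is a commutative linear algebraic group acting on a model of $B$. In suitable birational coordinates $\pi_B$ has an explicit log-canonical form (Theorem 2.2).
3. If $\pi_B$ has rank $2s$, the general fiber of $f$ has dimension at least $q-s$. It is coisotropic when $s=0$ (Corollary 6.3).

The main step is Theorem 2.4, which concerns arbitrary foliations $\mathcal F$ with $\mu_{\min}(\mathcal F)\ge 0$. Its closest predecessors are the following. 1) Bogomolov and McQuillan, and Campana and Păun, proved algebraicity of the leaves when $\mu_{\min}(\mathcal F)>0$ [BM, CP]. 2) Loray, Pereira and Touzet described the codimension one foliations with canonical singularities and numerically trivial canonical class [LPT2]. 3) Pereira and Touzet conjectured that a stable foliation with $c_1=0$ and $c_2\neq 0$ has algebraic leaves [PT]. Höring and Peternell proved this when all symmetric powers are stable [HP], building on a criterion of Druel [Dr2]. Theorem 2.4 needs no assumption on the codimension, the singularities, the stability or the symmetric powers.

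The results are stated in Section 2. Section 3 contains an interpolation statement for transcendental germs. Sections 4 and 5 prove the theorem on foliations, and Section 6 applies it to Poisson structures. The examples in Section 7 show that both sources of transcendence occur.

Two questions are left untouched. We do not classify the algebraic fibers of $f$. When $X$ is not simply connected we prove flatness (Theorem 2.5), but we do not construct a group action.

### 1.1 Poisson structures of rank two

The trichotomy behind the general result is already visible on $\mathbb P^3$.

1. A pencil of quadrics defines a Poisson structure with algebraic leaves.
2. The bivector $\partial_z\wedge\xi$, where $\xi$ is a general quadratic vector field in the $(x,y)$-plane, has leaves ruled by lines. Here $B$ is the plane and $\pi_B=0$. The transcendence is that of the differential equation $\xi$.
3. The bivector $\sum\lambda_{ij}\,x_i\partial_i\wedge x_j\partial_j$, with very general $\lambda_{ij}$, has general leaves containing no algebraic curve. Here $B=\mathbb P^3$ and $A$ is a torus.

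Theorem 2.2 says that no further mechanism appears in higher dimensions. A transcendental direction in a leaf is either symplectically paired with an algebraic direction, as in 2, or it comes from a linear flow, as in 3.

### 1.2 Relationship with Gelfand–Kirillov problems

A polynomial Poisson bracket of degree at most two on $\mathbb C^n$ extends to $\mathbb P^n$. Hence Theorem 2.2 applies to all Lie–Poisson brackets and to all quadratic brackets. Normal forms like (2.1) below are known for special classes of algebras. They appear in McConnell's work on non-algebraic solvable Lie algebras [Mc], and in the work of Goodearl and Launois on iterated Poisson polynomial algebras with a torus action [GL]. In those settings the group is present from the start. Here it has to be constructed.

## 2 Statement of the main Theorem 2.2

All varieties are complex. A *foliation* on a projective manifold $X$ is a saturated involutive subsheaf of $T_X$. A property holds at a *very general* point if it holds outside a countable union of proper subvarieties.

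**Definition 2.1.** A foliation is *purely transcendental* if no positive dimensional subvariety tangent to it passes through a very general point.

Every foliation $\mathcal F$ on $X$ has the form $f^{-1}\mathcal G$, where $f:X\dashrightarrow B$ is dominant with irreducible general fiber and $\mathcal G$ is purely transcendental ([LPT2, Section 2], see also [AD]). We call $(f,\mathcal G)$ the *algebraic reduction* of $\mathcal F$. It is unique up to birational equivalence, since $f$ contracts every subvariety tangent to $\mathcal F$ through a very general point. The foliation $\mathcal A\subset\mathcal F$ by fibers of $f$ is the *algebraic part* of $\mathcal F$. It contains every algebraically integrable subfoliation.

The *symplectic foliation* of a holomorphic Poisson structure $\pi$ is the saturation of the image of $\pi:\Omega^1_X\to T_X$.

**Theorem 2.2.** *Let $(X,\pi)$ be a simply connected projective Poisson manifold, and let $f:X\dashrightarrow B$ be the algebraic reduction of its symplectic foliation.*

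1. *$\mathbb C(B)$ is a Poisson subfield of $\mathbb C(X)$.*
2. *A connected commutative linear algebraic group $A$ acts on a birational model of $B$, and the bracket $\pi_B$ is induced by an element of $\wedge^2\mathrm{Lie}(A)$.*
3. *$\mathbb C(B)$ is a purely transcendental extension $K(x_1,\dots,x_a,y_1,\dots,y_b)$ of a field $K$ of Casimir functions of $\pi_B$, and*
$$\{x_i,x_j\}=\lambda_{ij}x_ix_j,\qquad \{x_i,y_j\}=\beta_{ij}x_i,\qquad \{y_i,y_j\}=\gamma_{ij},\tag{2.1}$$
*with $\lambda_{ij}\in\mathbb C$ and $\beta_{ij},\gamma_{ij}\in K$.*

Fano manifolds are simply connected, so the theorem covers every Poisson structure on them.

Fix a very ample line bundle $H$ on $X$, and assume $n:=\dim X\ge2$. Degrees and slopes are computed against $H^{n-1}$. We use the following known result.

**Theorem 2.3** ([BM], [CP, Theorem 1.1]). *A foliation $\mathcal F$ on a projective manifold with $\mu_{\min}(\mathcal F)>0$ is algebraically integrable.*

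We need its counterpart for slope zero. A vector bundle is *numerically flat* if it is an iterated extension of unitary flat bundles.

**Theorem 2.4.** *Let $\mathcal F$ be a foliation on a projective manifold $X$ with $\mu_{\min}(\mathcal F)\ge0$. Let $(f,\mathcal G)$ be its algebraic reduction and $\mathcal A$ its algebraic part. Set $\mathcal E:=(\mathcal F/\mathcal A)^{**}$.*

1. *$\mathcal E$ is a numerically flat vector bundle.*
2. *Every global section of $\mathcal E^{\otimes j}$ is the pull-back of a rational section of $\mathcal G^{\otimes j}$.*
3. *Suppose that $X$ is simply connected. Then $\mathcal E$ is trivial. Moreover, a connected commutative linear algebraic group $A$ acts on a projective model of $B$, and the rational vector fields in $H^0(X,\mathcal E)$ form a subspace of $\mathrm{Lie}(A)$ which generates a Zariski dense subgroup.*

The three parts are proved in Sections 4.3, 4.4 and 5. The first two give a statement valid for every fundamental group.

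**Theorem 2.5.** *Let $(X,\pi)$ be a projective Poisson manifold. Its symplectic foliation has a subfoliation $\mathcal F_0$, with algebraic part $\mathcal A_0$ and algebraic reduction $f_0:X\dashrightarrow B_0$, such that:*

1. *$\mathbb C(B_0)$ is a Poisson subfield of $\mathbb C(X)$;*
2. *$\mathcal E=(\mathcal F_0/\mathcal A_0)^{**}$ is a numerically flat vector bundle, and the bracket on $B_0$ is given by a global section of $\wedge^2\mathcal E$.*

## 3 Jets along a transcendental germ

Counting dimensions produces polynomials which vanish to high order along a non-algebraic leaf. This is the starting point of the algebraicity criteria in [Bos, BM]. We show here that, if the leaf has no algebraic subgerm at all, then *every* jet of high order is the jet of a polynomial of low degree.

Let $\Lambda\subset(\mathbb C^N,0)$ be a germ of a complex submanifold of dimension $e\ge1$, with local ring $(\mathcal O,\mathfrak m)$. Denote by $P_m$ the space of polynomials of degree at most $m$.

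**Proposition 3.1.** *Assume that every irreducible analytic subgerm $W\subset\Lambda$ of positive dimension has Zariski closure of dimension greater than $\dim W$. Then, for each positive integer $\lambda$, the map*
$$P_m\longrightarrow\mathcal O/\mathfrak m^{\lambda m+1}$$
*is surjective for all sufficiently large $m$.*

The proof uses two lemmas.

**Lemma 3.2.** *Under the same assumption, let $\kappa$ be a positive integer. There exist integers $d_j\ge1$, polynomials $s_j\in P_{d_j}$ and elements $t_j\in\mathfrak m^{\kappa d_j}$, for $1\le j\le e$, such that*
$$s_j-t_j\in(s_1,\dots,s_{j-1}),\qquad \dim\mathcal O/(s_1,\dots,s_j)=e-j.$$

**Proof:** Suppose that $s_1,\dots,s_{j-1}$ have been chosen. The ring $\bar{\mathcal O}=\mathcal O/(s_1,\dots,s_{j-1})$ has dimension $\delta=e-j+1\geq 1$. Let $V_d$ be the kernel of $P_d\to\bar{\mathcal O}/\mathfrak m^{\kappa d}\bar{\mathcal O}$. By the Hilbert–Samuel theorem, $V_d$ has codimension $O(d^\delta)$ in $P_d$.

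Let $W$ be a $\delta$-dimensional irreducible component of the germ defined by $\bar{\mathcal O}$. Its Zariski closure has dimension at least $\delta+1$. So the polynomials vanishing on $W$ form a subspace of $P_d$ of codimension at least $\binom{d+\delta+1}{\delta+1}$. For large $d$, none of these finitely many subspaces contains $V_d$. Take $d_j=d$, and take $s_j\in V_d$ outside their union. The element $t_j$ exists by the definition of $V_d$. $\Box$

**Lemma 3.3.** *Let $R$ be a commutative $\mathbb C$-algebra, and let $s_j,t_j\in R$, $1\le j\le e$, satisfy $s_j-t_j\in(s_1,\dots,s_{j-1})$. Let $U\subset R$ be a subspace which surjects onto $R/(s_1,\dots,s_e)$. Then, for all positive integers $a_1,\dots,a_e$, the subspace*
$$\sum_{0\le\alpha_j<a_j}s_1^{\alpha_1}\cdots s_e^{\alpha_e}\,U$$
*surjects onto $R/(t_1^{a_1},\dots,t_e^{a_e})$.*

**Proof:** We use induction on $e$, the case $e=0$ being trivial. Set $U'=\sum s_2^{\alpha_2}\cdots s_e^{\alpha_e}U$ and $I'=(t_2^{a_2},\dots,t_e^{a_e})$. The induction hypothesis for $R/(s_1)$ gives $R=U'+s_1R+I'$. Substituting this equality into itself repeatedly, we get
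$$R=\sum_{i<a_1}s_1^iU'+s_1^{a_1}R+I'.$$
Finally, $s_1=t_1$. $\Box$

**Proof of Proposition 3.1:** Apply Lemma 3.2 with $\kappa=2e\lambda$. The ring $\mathcal O/(s_1,\dots,s_e)$ has finite length, so $U=P_{c_0}$ surjects onto it for some $c_0$. Set $k=\lambda m+1$ and $a_j=\lceil k/(\kappa d_j)\rceil$. Then $t_j^{a_j}\in\mathfrak m^k$. By Lemma 3.3, the space $\mathcal O/\mathfrak m^k$ is spanned by polynomials of degree at most
$$c_0+\sum_j(a_j-1)d_j\ \le\ c_0+\frac{ek}{\kappa}\ \le\ c_0+\frac{m+1}2 .$$
This is at most $m$ for large $m$. $\Box$

## 4 Flatness

We keep the notation of Theorem 2.4, and we may assume that $e:=\operatorname{rank}\mathcal E\ge1$. In Sections 4.1 and 4.2 we convert Proposition 3.1 into a supply of sections of the symmetric powers of $\mathcal E^*$. Section 4.3 deduces flatness, and Section 4.4 deduces descent to $B$.

### 4.1 The jet bundle

Choose a smooth projective model $B\subset\mathbb P^N$, contained in no hyperplane. By flattening, we may assume that the image of each prime divisor of $X$ has codimension at most one in $B$. Let $\nu:\tilde X\to X$ be a birational morphism from a projective manifold, such that $g=f\circ\nu$ is a morphism. Write $H$ also for $\nu^*H$, and set $L=g^*\mathcal O(1)$. Since $H$ is big, $H^c\otimes L^{-1}$ has a nonzero section $\sigma$ for some $c>0$.

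Let $\tilde{\mathcal A}\subset\tilde{\mathcal F}$ be the induced foliations on $\tilde X$, and let $\tilde{\mathcal E}=(\tilde{\mathcal F}/\tilde{\mathcal A})^{**}$. Denote by $\tilde X^\circ$ the open set where $\tilde{\mathcal A}$ and $\tilde{\mathcal F}$ are subbundles of the tangent bundle. Denote by $X^\circ\subset X$ the open set over which $\nu$ is an isomorphism and which lies in $\tilde X^\circ$. Both complements have codimension at least two. Set
$$\mathcal V=\mathcal E^*\oplus\mathcal O_X,\qquad\tilde{\mathcal V}=\tilde{\mathcal E}^*\oplus\mathcal O_{\tilde X},\qquad R(k)=\binom{k+e}{e}.$$
Thus $S^k\tilde{\mathcal V}=\bigoplus_{i\le k}S^i\tilde{\mathcal E}^*$ has rank $R(k)$ on $\tilde X^\circ$. Define
$$W(k,l)=H^0(\tilde X^\circ,S^k\tilde{\mathcal V}\otimes H^l).$$
By Hartogs' theorem, an element of $W(k,l)$ also defines a section of $S^k\mathcal V\otimes H^l$ over the whole locally free locus of $\mathcal V$ in $X$. The *generic rank* of a space of sections is the rank of its evaluation at a general point.

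We call $x\in X^\circ$ *good* if it satisfies the following conditions, where $b=g(x)$.

- The map $g$ is smooth over a neighborhood of $b$, the foliation $\mathcal G$ is regular at $b$, and $\sigma(x)\ne0$.
- No positive dimensional subvariety tangent to $\mathcal G$ passes through $b$.
- Each $W(k,l)$ attains its generic rank at $x$.

A very general point is good.

Near a point of $\tilde X^\circ$ there are analytic coordinates $(u,t,z)$ with $\tilde{\mathcal A}=\langle\partial_u\rangle$ and $\tilde{\mathcal F}=\langle\partial_u,\partial_t\rangle$. Frames of $L$ pulled back from $B$ have transition functions independent of $u$. Let $J^k_m$ be the holomorphic vector bundle on $\tilde X^\circ$ of $k$-jets, along the leaves of $\tilde{\mathcal F}$, of those sections of $L^m$ which are independent of $u$. Filtering by the order of vanishing, we get
$$\operatorname{gr}J^k_m=S^k\tilde{\mathcal V}\otimes L^m.\tag{4.1}$$

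**Lemma 4.1.** *Let $x$ be good and let $\lambda$ be a positive integer. For all large $m$, the bundle $J^{\lambda m}_m$ is generated at $x$ by global sections.*

**Proof:** Let $\Lambda$ be the germ at $b$ of the leaf of $\mathcal G$. It satisfies the assumption of Proposition 3.1, because $x$ is good. The fiber of $J^k_m$ at $x$ is $\mathcal O_{\Lambda}/\mathfrak m^{k+1}$. Forms of degree $m$ on $\mathbb P^N$ give global sections of $J^k_m$, and Proposition 3.1 says that they span this fiber when $k=\lambda m$. $\Box$

**Corollary 4.2.** *Let $Z\subset\tilde X^\circ$ be a connected locally closed submanifold through a good point. Let $\lambda$ and $a$ be positive integers. For all large $m$, and every finite dimensional subspace $P\subset H^0(Z,H^{am})$,*
$$h^0\big(Z,S^{\lambda m}\tilde{\mathcal V}\otimes H^{(a+c)m}\big)\ \ge\ R(\lambda m)\dim P.$$

**Proof:** Lemma 4.1 gives an injection $\mathcal O_Z^{R(\lambda m)}\to J^{\lambda m}_m|_Z$. Tensor it with $H^{am}$, apply (4.1), and multiply by $\sigma^m$. $\Box$

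**Corollary 4.3.** *$\mathcal E$ is semistable of degree zero.*

**Proof:** Let $C\subset X^\circ$ be a complete intersection curve through a good point. By Lemma 4.1, the restriction of $J_m^{\lambda m}$ to $C$ has non-negative degree for large $m$. By (4.1), this means
$$\frac{\lambda}{e+1}\deg\mathcal E^*|_C+\deg L|_C\ \ge\ 0.$$
As $\lambda$ is arbitrary, $\deg\mathcal E\le0$. On the other hand $\mu_{\min}(\mathcal E)\ge\mu_{\min}(\mathcal F)\ge0$. $\Box$

### 4.2 The generic rank of the space of sections

Choose a very general flag of smooth complete intersections
$$X=X_n\supset\dots\supset X_2=S\supset X_1=C,$$
where $X_{i-1}\subset X_i$ is cut out by a section of $H^{d_i}$ and the $d_i$ are large. Set $X_i^\circ=X_i\cap X^\circ$. Then $C\subset X^\circ$, the set $S\setminus X^\circ$ is finite, and $C$ contains a good point. The reflexive sheaf $\mathcal V$ is locally free along $S$. Its restrictions to $S$ and to $C$ are semistable of degree zero [MR]. So is $S^k\mathcal V|_C$, for every $k$.

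**Lemma 4.4.** *There is a function $p(l)=H^n\,l^n/n!+O(l^{n-1})$, independent of $k$, with the following property. If $W\subset H^0(X^\circ,S^k\mathcal V\otimes H^l)$ has generic rank at most $\rho$, then $\dim W\le\rho\,p(l)$.*

**Proof:** Define $p_1(l)=l\deg H|_C+1$ for $l\ge0$, and $p_1(l)=0$ for $l<0$. Set $p_i(l)=\sum_{j\ge0}p_{i-1}(l-jd_i)$. Then $p=p_n$ has the stated leading term. We prove the bound $\rho\,p_i(l)$ on $X_i^\circ$ by induction on $i$.

On $C$, semistability shows that a section vanishing at $p_1(l)$ points is zero. Each point imposes at most $\rho$ conditions on $W$.

For $i>1$, let $W_j\subset W$ consist of the sections vanishing to order at least $j$ along $X^\circ_{i-1}$. Divide by the $j$-th power of the equation of $X_{i-1}$ and restrict. This embeds $W_j/W_{j+1}$ in $H^0(X_{i-1}^\circ,S^k\mathcal V\otimes H^{l-jd_i})$, as a subspace of generic rank at most $\rho$. Now sum over $j$. $\Box$

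**Proposition 4.5.** *For every $\varepsilon>0$ there is a positive integer $a'$ with the following property. For every $\lambda$ and all large $m$, the generic rank of $W(\lambda m,a'm)$ is at least $(1-\varepsilon)R(\lambda m)$.*

**Proof:** Let $\rho$ be the generic rank of $W(\lambda m,(a+c)m)$. Corollary 4.2, with $Z=\tilde X^\circ$, and Lemma 4.4 give
$$\rho\,p((a+c)m)\ \ge\ R(\lambda m)\,h^0(X,H^{am}).$$
The ratio $h^0(X,H^{am})/p((a+c)m)$ tends to $(a/(a+c))^n$. Choose $a$ so that this limit exceeds $1-\varepsilon$, and set $a'=a+c$. $\Box$

The point of the proposition is that $a'$ does not depend on $\lambda$. We combine it with an elementary remark.

**Remark 4.6.** Let $\mu_0,\dots,\mu_e$ be real numbers with $\mu_0>0$. There is an $\varepsilon>0$ such that, for large $k$, at least $2\varepsilon R(k)$ of the multi-indices $(k_0,\dots,k_e)$ of sum $k$ satisfy $\sum k_i\mu_i>k\mu_0/2$. Indeed, this inequality defines a non-empty open subset of the simplex.

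**Lemma 4.7.** *Let $\Gamma\subset S$ be a smooth connected projective curve through a good point. Then $\mathcal V|_\Gamma$ has no quotient of negative degree.*

**Proof:** List the Harder–Narasimhan slopes of $\mathcal V|_\Gamma$, with multiplicity, as $\mu_0\le\dots\le\mu_e$. Suppose that $\mu_0<0$. The slopes of $S^k\mathcal V|_\Gamma$ are the numbers $\sum k_i\mu_i$. By Remark 4.6, for large $k$ this bundle has a quotient of rank at least $2\varepsilon R(k)$, all of whose slopes are less than $k\mu_0/2$.

Take $a'$ as in Proposition 4.5. Then take $\lambda$ with $\lambda\mu_0/2+a'\deg H|_\Gamma<0$, and set $k=\lambda m$. The twist of the above quotient by $H^{a'm}$ has no nonzero sections. Hence $W(\lambda m,a'm)$ has rank at most $(1-2\varepsilon)R(\lambda m)$ at the good point. This contradicts Proposition 4.5. $\Box$

### 4.3 Proof of Theorem 2.4, part 1

Choose a Jordan–Hölder filtration $0=V_0\subset\dots\subset V_h=\mathcal V|_S$ by saturated subsheaves, with slope stable quotients of degree zero. The $V_j$ are reflexive, hence locally free. Set
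$$V=\bigoplus_j(V_j/V_{j-1})^{**}.$$

**Step I:** *Each summand of $V$ is unitary flat.*

Outside finitely many points, $S^k\mathcal V|_S$ has a filtration with associated graded bundle $S^kV$. Apply Corollary 4.2 to $Z=S\cap X^\circ$, and use Hartogs' theorem. With $a'=a+c$, we get
$$h^0(S,S^{\lambda m}V\otimes H^{a'm})\ \ge\ R(\lambda m)\,h^0(S,H^{am})=\frac{\lambda^ea^2(H^2\cdot S)}{2\,e!}\,m^{e+2}+o(m^{e+2}).\tag{4.2}$$

Fix a Kähler form $\omega\in c_1(H|_S)$. By [Do], each summand of $V$ has a Hermite–Einstein metric. The curvature $\Theta$ of the direct sum satisfies $\Theta\wedge\omega=0$. Let $\mathbb P(V)$ be the bundle of rank one quotients of $V$, and give $\mathcal O(1)$ the induced metric. At the point defined by a unit vector $v$, the Chern form of $\mathcal O(1)$ is the direct sum of the vertical Fubini–Study form $\omega_{FS}$ and the horizontal form
$$\theta_v=\frac{i}{2\pi}\langle\Theta v,v\rangle.$$
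Since $\theta_v\wedge\omega=0$, the eigenvalues of $\theta_v$ relative to $\omega$ are $\pm\tau(v)$, for a continuous function $\tau\ge0$ on $\mathbb P(V)$.

The Chern form of $\mathcal L=\mathcal O(\lambda)\otimes H^{a'}$ is positive definite exactly where $\tau<a'/\lambda$. Its top power is
$$\binom{e+2}{2}\lambda^e\,(a'^2-\lambda^2\tau^2)\,\omega_{FS}^e\wedge\omega^2.$$
Demailly's holomorphic Morse inequality [De] bounds $h^0(\mathcal L^m)$, up to $o(m^{e+2})$, by $m^{e+2}/(e+2)!$ times the integral of this form over the positive definite locus. Let $\operatorname{vol}$ be the probability measure proportional to $\omega_{FS}^e\wedge\omega^2$. We obtain
$$h^0(S,S^{\lambda m}V\otimes H^{a'm})\ \le\ \frac{\lambda^ea'^2(H^2\cdot S)}{2\,e!}\operatorname{vol}\{\tau<a'/\lambda\}\,m^{e+2}+o(m^{e+2}).\tag{4.3}$$

Comparing (4.2) and (4.3), we see that $\operatorname{vol}\{\tau<a'/\lambda\}\ge(a/a')^2$. Let first $\lambda$, and then $a$, tend to infinity. It follows that $\tau$ vanishes almost everywhere, hence everywhere. Thus $\theta_v=0$ for all $v$, and $\Theta=0$.

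**Step II:** *Each $V_j$ is a subbundle of $\mathcal V|_S$.*

By Step I, every $\det V_j$ is numerically trivial. Suppose that $V_j\to\mathcal V|_S$ drops rank at a point $y$. Choose a smooth connected curve $\Gamma\subset S$ through $y$ and through a good point. The saturation of $V_j|_\Gamma$ in $\mathcal V|_\Gamma$ has positive degree. As $\deg\mathcal V|_\Gamma=0$, this contradicts Lemma 4.7.

**Step III:** By Steps I and II, $\mathcal V|_S$ is numerically flat. So $\mathcal E$ is a reflexive semistable sheaf with
$$c_1(\mathcal E)\cdot H^{n-1}=0,\qquad ch_2(\mathcal E)\cdot H^{n-2}=0.$$
By [Si, Theorem 2], such a sheaf is locally free, and is an iterated extension of stable bundles with vanishing Chern classes. These are unitary flat by [UY]. $\Box$

### 4.4 Proof of Theorem 2.4, part 2

Let $x$ be a good point, and let $Y$ be the fiber of $g$ through $x$. It is a connected projective manifold contained in $\tilde X^\circ$. Near $Y$ we have $\tilde{\mathcal E}=g^*\mathcal G$, so $\tilde{\mathcal V}|_Y$ is trivial. Let $\Gamma$ be the normalization of an irreducible curve in $Y$ through $x$. The bundles $\tilde{\mathcal V}|_\Gamma$ and $\nu^*\mathcal V|_\Gamma$ are identified near $x$.

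**Claim 4.8.** *This identification extends to an isomorphism over $\Gamma$.*

**Proof:** Both bundles have degree zero, by part 1. So it suffices to prove the inclusion $\tilde{\mathcal V}|_\Gamma\subset\nu^*\mathcal V|_\Gamma$. Suppose that it fails at a point $y$, with local parameter $z$. There is a local basis $w_0,\dots,w_e$ of $\tilde{\mathcal V}|_\Gamma$ such that the $z^{\mu_i}w_i$ form a basis of $\nu^*\mathcal V|_\Gamma$, where the $\mu_i$ are integers and $\mu_0\ge1$.

An element of $W(k,l)$ is regular in the symmetric powers of both bundles. Hence its coefficient of $\prod w_i^{k_i}$ is regular at $y$ and vanishes there to order at least $\sum k_i\mu_i$. By Remark 4.6, for large $k$ this order exceeds $k/2$ for at least $2\varepsilon R(k)$ of the monomials.

Take $a'$ as in Proposition 4.5, and set $k=\lambda m$. Choose $\rho\ge(1-\varepsilon)R(k)$ elements of $W(k,a'm)$ which are independent at $x$. Their wedge product is a nonzero section of
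$$\wedge^\rho\big(S^k\tilde{\mathcal V}|_\Gamma\big)\otimes H^{\rho a'm},$$
which is a direct sum of copies of $H^{\rho a'm}|_\Gamma$. Any set of $\rho$ monomials contains at least $\varepsilon R(k)$ of the monomials singled out above. So the wedge product vanishes at $y$ to order at least $\varepsilon R(k)k/2$. Since $\rho\le R(k)$, we get
$$\varepsilon\lambda/2\ \le\ a'\deg H|_\Gamma.$$
This is false for large $\lambda$. $\Box$

Write a global section of $\mathcal E^{\otimes j}$ in terms of a rational basis of $\mathcal G^{\otimes j}$. For very general $x$, Claim 4.8 shows that its coefficients are constant on every curve in $Y$ through $x$. Hence they are constant on $Y$. A rational function which is constant on the very general fiber of $g$ belongs to $\mathbb C(B)$. This proves part 2. $\Box$

## 5 The group action

We prove part 3 of Theorem 2.4. Assume that $X$ is simply connected. Then unitary flat bundles on $X$ are trivial and $H^1(X,\mathcal O_X)=0$. Consequently
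$$\mathcal E=\mathfrak e\otimes\mathcal O_X,\qquad\mathfrak e:=H^0(X,\mathcal E).$$
By part 2, we may regard $\mathfrak e$ as a space of rational vector fields on $B$. They may have poles along divisors of $B$ which are not dominated by any divisor of $X$. We first show that their flows are nevertheless birational. Then we linearize them.

### 5.1 The flows are birational

By our choice of $B$, the fiber dimension of $f$ does not jump along a divisor. After removing a subset of codimension two from $X^\circ$, the morphism $f:X^\circ\to B$ is therefore equidimensional, hence flat. Each $v\in\mathfrak e$ is, locally on $X^\circ$, the projection of a holomorphic section $\tilde v$ of $\mathcal F$. So $f^*v$ is regular, and by flatness $v$ is regular on the open set $f(X^\circ)$. For $v,w\in\mathfrak e$, the local fields $[\tilde v,\tilde w]$ project to $[v,w]$. Their classes glue to a section of $\mathcal E$. Thus $\mathfrak e$ is a Lie algebra of vector fields.

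Choose a finite morphism $p:X\to\mathbb P^n$ and a line $\ell$ with $p^{-1}(\ell)\subset X^\circ$. Let $U'$ be a connected analytic neighborhood of $\ell$, so small that $U=p^{-1}(U')$ is relatively compact in $X^\circ$.

**Lemma 5.1.** *Every meromorphic function on $U$ is the restriction of a rational function on $X$.*

**Proof:** Every meromorphic function on a connected neighborhood of a line in $\mathbb P^n$ is rational [Ch]. The meromorphic functions on $U$ thus form a vector space of dimension at most $\deg p$ over $\mathbb C(\mathbb P^n)$. Its subspace $\mathbb C(X)$ already has that dimension. $\Box$

Let $\Delta\subset\mathfrak e$ be a small ball around the origin. For $\xi\in\Delta$, the time one flow $\phi_\xi$ of $\xi$ is defined on $f(U)$. By Lemma 5.1, the map $\phi_\xi\circ f$ extends to a rational map $\psi_\xi:X\dashrightarrow B$. Its differential kills $\mathcal A$. So $\psi_\xi=\Phi_\xi\circ f$, for a rational self-map $\Phi_\xi$ of $B$ extending $\phi_\xi$. The composition $\Phi_{-\xi}\circ\Phi_\xi$ is the identity on a non-empty analytic open set. Hence $\Phi_\xi$ is birational.

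We will use the usual formula for the derivative of the exponential map. For $u\in\mathbb C(B)$ and $\eta\in\mathfrak e$,
$$\partial_\eta(u\circ\Phi_\xi)=v(u\circ\Phi_\xi),\qquad v=\int_0^1e^{t\,\mathrm{ad}\,\xi}(\eta)\,dt.\tag{5.1}$$
For $\Delta$ small, $\eta\mapsto v$ is a linear automorphism of $\mathfrak e$.

### 5.2 Linearization

**Lemma 5.2.** *There exist a line bundle $M$ on $X$, a point $\xi_0\in\Delta$, and sections $s_0(\xi),\dots,s_N(\xi)$ of $M$, holomorphic in $\xi$ near $\xi_0$, which have no common divisor and define $\psi_\xi:X\dashrightarrow B\subset\mathbb P^N$.*

**Proof:** Each $\psi_\xi$ is defined by sections, without common divisor, of some line bundle $M_\xi$. The group $\mathrm{Pic}(X)$ is countable. By Baire's theorem there is an $M$ such that $\{\xi:M_\xi\cong M\}$ is contained in no proper analytic subset of $\Delta$. Choose $\xi_0$ in this set.

For each $\xi$, consider the tuples $(s_i)\in H^0(X,M)^{N+1}$ whose value at every $x\in U$ lies on the line $\psi_\xi(x)$. They are the solutions of a system of linear equations depending holomorphically on $\xi$. The existence of a nonzero solution is thus an analytic condition on $\xi$. By the choice of $M$, it holds on all of $\Delta$.

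At $\xi_0$ there is a solution without common divisor, so the solution space is one dimensional there. It is then one dimensional near $\xi_0$, and it has a holomorphic generator. Having no common divisor is an open condition. $\Box$

Write $s_i=s_i(\xi_0)$ and $u_i=s_i/s_0$. The $u_i$ generate $\mathbb C(B)$, because $\Phi_{\xi_0}$ is birational. Fix $v\in\mathfrak e$. Choose $\eta$ corresponding to $v$ under (5.1) at $\xi_0$, and set $\dot s_i=\partial_\eta s_i(\xi_0)$. Then
$$\frac{v(u_i)}{u_i}=\frac{\dot s_i}{s_i}-\varphi,\qquad\varphi:=\frac{\dot s_0}{s_0}.\tag{5.2}$$

**Lemma 5.3.** *The function $\varphi$ belongs to $\mathbb C(B)$.*

**Proof:** Each component of the divisor of $s_0(\xi)$ is a component of the zero divisor of some $s_0(\xi)/s_i(\xi)\in\mathbb C(B)$. So it is invariant under $\mathcal A$. A general fiber $Y^\circ$ of $X^\circ\to B$ is a connected leaf of the regular foliation $\mathcal A|_{X^\circ}$. It is therefore either contained in such a component or disjoint from it.

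Hence $h_\xi=s_0(\xi)/s_0$ is a unit on $Y^\circ$ for $\xi$ near $\xi_0$. The group $\mathcal O(Y^\circ)^\times/\mathbb C^\times$ is finitely generated, since a unit is determined up to a scalar by its divisor on a smooth compactification. For $y,y'\in Y^\circ$, the continuous function $\xi\mapsto h_\xi(y)/h_\xi(y')$ thus takes only countably many values. It equals $1$ at $\xi_0$, hence near $\xi_0$. Differentiating, we find that $\varphi$ is constant on $Y^\circ$. $\Box$

Let $Q$ be the finite dimensional space of those $u\in\mathbb C(B)$ for which $us_0\in H^0(X,M)$. It contains $u_0=1,u_1,\dots,u_N$.

**Lemma 5.4.** *The operator $D(u)=v(u)+\varphi u$ maps $Q$ to itself.*

**Proof:** By Lemma 5.3, $D(u)\in\mathbb C(B)$. Write $us_0=u's_i$. Then $u'$ is regular on $X^\circ\cap\{s_i\ne0\}$, and (5.2) gives
$$D(u)\,s_0=v(u')\,s_i+u'\,\dot s_i.$$
The right hand side is regular on this open set, since locally $v(u')=\tilde v(u')$. As $i$ varies, these open sets cover $X$ up to codimension two. $\Box$

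**Proof of Theorem 2.4, part 3:** The space $Q$ does not depend on $v$. It defines a birational map from $B$ onto a subvariety $B^+$ spanning a projective space. For $u,u'\in Q$ we have
$$v(u/u')=\frac{D(u)u'-uD(u')}{u'^2}.$$
So $v$ is the restriction to $B^+$ of the linear vector field defined by $D$. Let $G$ be the group of projective transformations preserving $B^+$. It is a linear algebraic group, it acts faithfully on $B^+$, and $\mathfrak e\subset\mathrm{Lie}(G)$.

By Chevalley's theorem [Bor, Corollary 7.9], the derived algebra $[\mathfrak e,\mathfrak e]$ is the Lie algebra of a connected algebraic subgroup of $G$. Its general orbits are algebraic and tangent to $\mathcal G$. They are points, since $\mathcal G$ is purely transcendental. Thus $[\mathfrak e,\mathfrak e]=0$. Take $A$ to be the Zariski closure of $\exp(\mathfrak e)$. $\Box$

## 6 The Poisson bracket on the base

Let $(X,\pi)$ be a projective Poisson manifold with $\pi\neq0$, and let $\mathcal F$ be its symplectic foliation. Denote by
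$$\mathcal F_+\subset\mathcal F_0\subset\mathcal F$$
the terms of the Harder–Narasimhan filtration of $\mathcal F$ which collect the slopes $>0$ and $\ge0$ respectively. The Lie bracket induces $\mathcal O_X$-linear maps $\wedge^2\mathcal F_+\to\mathcal F/\mathcal F_+$ and $\wedge^2\mathcal F_0\to\mathcal F/\mathcal F_0$. Both vanish by comparison of slopes. So $\mathcal F_+$ and $\mathcal F_0$ are foliations.

**Lemma 6.1.** *Outside codimension two, the image of $\pi$ in $\wedge^2(T_X/\mathcal F_+)$ lies in $\wedge^2(\mathcal F_0/\mathcal F_+)$.*

**Proof:** Work on the open set where the three foliations are subbundles. There $\pi$ is a section of $\wedge^2\mathcal F$. Contraction with its image gives a homomorphism
$$(\mathcal F/\mathcal F_+)^*\longrightarrow\mathcal F/\mathcal F_+\longrightarrow\mathcal F/\mathcal F_0.$$
All slopes of the source are non-negative, and all slopes of the target are negative. So the composition vanishes. A bivector whose contraction takes values in a subbundle is a section of the second exterior power of that subbundle. $\Box$

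**Proof of Theorem 2.5:** By Theorem 2.3, $\mathcal F_+$ is algebraically integrable. Hence it lies in the algebraic part $\mathcal A_0$ of $\mathcal F_0$. Theorem 2.4 applies to $\mathcal F_0$, so $\mathcal E=(\mathcal F_0/\mathcal A_0)^{**}$ is numerically flat. By Lemma 6.1, the image of $\pi$ modulo $\mathcal A_0$ is a global section $r$ of $\wedge^2\mathcal E$. By part 2 of Theorem 2.4, $r$ is the pull-back of a rational bivector on $B_0$. For $u,u'\in\mathbb C(B_0)$ we get
$$\{u,u'\}=r(du,du')\in\mathbb C(B_0).\qquad\Box$$

**Proposition 6.2.** *Parts 1 and 2 of Theorem 2.2 hold.*

**Proof:** Now $X$ is simply connected. Let $A$ and $\mathfrak e\subset\mathrm{Lie}(A)$ be given by part 3 of Theorem 2.4 for $\mathcal F_0$, and let $B_0^+$ be the model on which $A$ acts. Then $r\in H^0(X,\wedge^2\mathcal E)=\wedge^2\mathfrak e$.

The general fibers of $f_0$ are irreducible and tangent to $\mathcal F$. So $\mathcal F$ is the pull-back of a foliation $\mathcal F'$ on $B_0^+$. The vector fields in $\mathfrak e$ are tangent to $\mathcal F'$, hence their flows preserve it. The stabilizer of $\mathcal F'$ is Zariski closed, and therefore $A$ preserves $\mathcal F'$.

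Let $h:B_0^+\dashrightarrow B$ be the algebraic reduction of $\mathcal F'$. By uniqueness of algebraic reductions, $h\circ f_0$ is the algebraic reduction $f$ of $\mathcal F$, and $A$ permutes the general fibers of $h$. So $A$ acts rationally on $B$, and $h$ is equivariant. By Weil's theorem [We], the action is regular on a birational model of $B$. The derivations in $\mathfrak e$ preserve $\mathbb C(B)$. Hence so does the bracket $r\in\wedge^2\mathfrak e$. $\Box$

**Proof of Theorem 2.2, part 3:** Set $K=\mathbb C(B)^A$. By Rosenlicht's theorems on rational quotients and on cross sections for connected solvable groups [Ro], $\mathbb C(B)$ is the function field of a homogeneous space of $A_K$ with a $K$-point. Since $A$ is commutative, this space is a quotient group of $A_K$. The group $A$ is the product of a torus and a vector group. So the quotient is isomorphic to $\mathbb G_m^a\times\mathbb G_a^b$ over $K$.

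Let $x_i$ and $y_j$ be the coordinates on it. The $x_i$ come from characters $\chi_i$ of $A$. For $v\in\mathrm{Lie}(A)$ we have
$$v(x_i)=d\chi_i(v)\,x_i,\qquad v(y_j)\in K,\qquad v(K)=0.$$
Applying $r$ to pairs of coordinates gives (2.1). $\Box$

**Corollary 6.3.** *In Theorem 2.2, let $2q$ and $2s$ be the generic ranks of $\pi$ and $\pi_B$. Let $t$ be the codimension of a general fiber $Y$ of $f$ in its symplectic leaf. At a general point of $Y$, the restriction of the symplectic form to $Y$ has kernel of dimension $t-2s$. Consequently $\dim Y\ge q-s$, and $Y$ is coisotropic if $s=0$.*

**Proof:** Let $T\subset\mathcal F_x$ be the tangent space of $Y$ at a general point $x$. The bivector $\pi$ identifies $(\mathcal F_x/T)^*$ with the symplectic orthogonal $T^\perp$. Under this identification, the form on $T^\perp$ is $\pi_B$, up to sign. Hence $\dim(T\cap T^\perp)=t-2s$. The inequality $t-2s\le\dim T=2q-t$ gives $t\le q+s$. If $s=0$, then $T^\perp\subset T$. $\Box$

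**Corollary 6.4.** *Suppose that the symplectic foliation of a projective Poisson manifold $(X,\pi)$ is purely transcendental. Then its tangent sheaf is a numerically flat vector bundle. If $X$ is simply connected, then*
$$\pi=\sum_{i=1}^qv_{2i-1}\wedge v_{2i}$$
*for commuting holomorphic vector fields $v_1,\dots,v_{2q}$ on $X$.*

**Proof:** Here $\mathcal A_0=0$ and $\mathcal F_+=0$. By Lemma 6.1, $\pi$ is a section of $\wedge^2\mathcal F_0$, so $\mathcal F=\mathcal F_0=\mathcal E$. In the simply connected case $\mathfrak e=H^0(X,\mathcal F)$ is abelian of dimension $2q$, and $\pi\in\wedge^2\mathfrak e$ is non-degenerate. Choose a Darboux basis. $\Box$

## 7 Examples

Theorem 2.2 constrains the bracket on $B$ but not the foliation on $B$. The first example shows that this is unavoidable. The second shows that every even rank occurs for $\pi_B$.

**Example 7.1.** Let $\mathcal G$ be a purely transcendental foliation with locally free tangent sheaf on a simply connected projective manifold $B$. For instance, take any foliation by curves on $\mathbb P^N$ which is not algebraically integrable. The bundle $\mathcal G$ is a Lie algebroid, so the total space of $\mathcal G^*$ carries a fiberwise linear Poisson structure. In local coordinates $(z,p)$ its terms have the forms $\partial_{p_i}\wedge\partial_{z_j}$ and $p_k\partial_{p_i}\wedge\partial_{p_j}$, with coefficients depending on $z$. Hence it extends to the projective completion $X$ of $\mathcal G^*$.

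The general symplectic leaf is the cotangent bundle of a leaf of $\mathcal G$. The algebraic reduction is the projection $X\to B$. Its fibers are Lagrangian, and $\pi_B=0$.

**Example 7.2.** Choose $\alpha_1,\dots,\alpha_{2s+1}\in\mathbb C$ linearly independent over $\mathbb Q$. Let $(\lambda_{ij})$ be a skew matrix whose kernel is spanned by $(\alpha_i)$. The bracket $\{x_i,x_j\}=\lambda_{ij}x_ix_j$ extends to $\mathbb P^{2s+1}$. Its symplectic foliation is defined by the form $\sum\alpha_i\,dx_i/x_i$.

Consider a complete algebraic curve meeting the torus and tangent to this foliation. Taking residues on its normalization, we get $\sum\alpha_i\operatorname{ord}_y(x_i)=0$ at every point $y$. So every $x_i$ is constant on the curve, which is absurd. The foliation is thus purely transcendental, and $\pi_B$ has rank $2s$.

The product of Examples 7.1 and 7.2 has $\dim Y=q-s$. So the bound in Corollary 6.3 is sharp.

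**Remark 7.3.** Some hypothesis on $X$ is needed for part 2 of Theorem 2.2. Let $X$ be a simple abelian variety, with a nonzero translation invariant bivector of rank less than $\dim X$. A curve tangent to the symplectic foliation would generate a proper abelian subvariety, so there is none, and $B=X$. But a connected linear algebraic group acts trivially on every birational model of $X$. Theorem 2.5 still applies.
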